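\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\la}{\lessapprox}
\newcommand{\jx}{\langle x\rangle}

\title[NLS below $L^2$]{On the minimal regularity of the initial condition for focusing nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\bf Abstract}\\
The focusing Schr\"odinger equation with a mass-subcritical power is well posed in $L^2$. Scaling suggests that one could go lower, for small powers as far as the Dirac mass, and for the integrable one-dimensional cubic equation it is known that one can go below $L^2$. We prove that for the other powers one cannot, with a restriction on the power when $d\ge5$. For every $s<0$ there is a dense set of data in $H^s$ each of which generates a continuum of solutions, all of them limits of finite energy solutions. The cause is an infinite chain of modulational instabilities, which carries information down from infinite frequency in an arbitrarily short time.

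\medskip
\noindent{\bf R\'esum\'e}\\
On montre que l'\'equation de Schr\"odinger focalisante $L^2$-sous-critique n'est bien pos\'ee dans aucun espace $H^s$ avec $s<0$, hormis le cas cubique en dimension un, et sous une restriction sur la puissance si $d\ge5$. Chaque donn\'ee d'un ensemble dense engendre un continuum de solutions, toutes limites de solutions d'\'energie finie.}

\section{Introduction}

We consider the initial value problem for the focusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
\left\{\begin{array}{rcl}
iu_t+\Delta u+|u|^\al u&=&0,\qquad x\in\R^d,\quad t>0,\\
u(0,x)&=&u_0(x),
\end{array}\right.
\end{equation}
in the mass-subcritical range
\begin{equation}\label{range}
0<\al<\frac4d,\qquad (d-2)\al<2 .
\end{equation}
The second condition follows from the first if $d\le4$, and it holds in every dimension if $\al\le 2/d$. We ask how rough $u_0$ may be.

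By a theorem of Tsutsumi \cite{Ts}, the problem is globally well posed in $L^2$. The scaling exponent $s_c=\frac d2-\frac2\al$ is negative, so there is room below $L^2$. When $\al<2/d$ we even have $s_c<-d/2$, and the Dirac mass is a subcritical datum. In that range Banica and Vega \cite{BV} solved \eqref{nls} for $u_0\in a\delta+L^2$, with uniqueness among $L^2$ perturbations of the explicit solution. They presented this as part of the wider problem of finding the least regularity at which the equation is well posed.

The known obstruction at $s=0$ comes from Galilean invariance. Kenig, Ponce and Vega \cite{KPV} showed that the flow of the one-dimensional cubic equation is not uniformly continuous in $H^s$ for $s<0$, and Christ, Colliander and Tao \cite{CCT} treated other powers. This excludes a Picard iteration in $H^s$, but it does not exclude well-posedness. Indeed, Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved that for $(d,\al)=(1,2)$ the solution map extends from the Schwartz class to a continuous map $H^s\to C([0,T];H^s)$, for all $s>-1/2$ and $T>0$. Their proof uses complete integrability. See \cite{VV,Gr} for other spaces of data, and \cite{BV2} for a survey of the cubic case.

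Failure of continuity itself is known through norm inflation. The results we know of concern either $s\le-d/2$ \cite{CCT}, or polynomial nonlinearities \cite{CDS,Ki,Oh}, among which only the one-dimensional cubic one is mass-subcritical. None of them covers a mass-subcritical power with $s$ close to $0$.

It is then natural to ask whether the theorem of \cite{HKV} reflects a general property of subcritical equations, or whether it is a consequence of integrability. Our main result gives the answer.

\begin{theorem}\label{main}
Assume \eqref{range} and $(d,\al)\ne(1,2)$, and let $s<0$. There is a dense subset of $H^s(\R^d)$, made of $C^\infty$ functions, each element $u_0$ of which has the following property. For every $\beta\in[0,1]$ the problem \eqref{nls} has a solution in the sense of distributions
$$u^\beta\in C([0,1];H^s)\cap L^{1+\al}([0,1];L^{2+2\al}_{loc})$$
such that:

i) $u^\beta$ is the limit, in both spaces, of a sequence of solutions with data in $C_c^\infty$;

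ii) if $\beta\neq\beta'$, then $u^\beta$ and $u^{\beta'}$ differ on every interval $[0,T]$.
\end{theorem}

Together with \cite{Ts} and \cite{HKV}, this locates the Sobolev threshold.

\begin{corollary}
Under \eqref{range}, the problem \eqref{nls} is well posed in some $H^s$ with $s<0$ if and only if $(d,\al)=(1,2)$. In all other cases, whatever $s<0$ and $T>0$, the solution map defined on $C_c^\infty$ has no continuous extension to any nonempty open subset of $H^s$, even with values in $\mathcal D'((0,T)\times\R^d)$.
\end{corollary}

Let us describe the mechanism. The datum is a sum of generations of wave packets. Generation $j$ lives at frequencies of size $N_j$. It consists of a flat \emph{pump} of amplitude $N_j^\epsilon$ and two weaker \emph{probes}. A ripple of size about $1/N_{j+1}$ on the pump, which we call a \emph{seed}, is amplified by modulational instability during a short time $t_j$. At time $t_j$ the three packets cross each other exactly at the position of the pump of generation $j-1$. Relative to that pump, their frequencies are close to $N_j$, $4N_j$ and $3N_j$, and
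\begin{equation}\label{res}
2+1-2=1,\qquad 2\cdot1+4-2\cdot3=0,\qquad 2\cdot1^2+4^2-2\cdot3^2=0 .
\end{equation}
Through this five-wave resonance they leave on the older pump a new seed, proportional to the one they received. The constant of proportionality contains $\partial_z^3(|z|^\al z)$, which vanishes exactly when $\al=2$. Since $t_j\to0$, the number $\beta$ can be placed in a seed of arbitrarily high generation, where it disappears from the limit datum, and it still reaches all the earlier generations.

There are two difficulties. The first is that the instability also amplifies errors. This is harmless here because its growth rate coincides with the rate in the $L^2$ a priori estimate. The second is that after time $t_j$ we can no longer describe generation $j$, which is large and unstable. We must nevertheless show that it disturbs the earlier generations by much less than the seed. For this we prove localization bounds that are polynomial in the size of the data and survive rough perturbations.

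Several ingredients have known sources. The instability is that of Benjamin and Feir \cite{BF}, and the use of high order approximate solutions follows Grenier \cite{Gre}. Resonant transfer from high to low frequencies is the basis of \cite{CDS}. Section \ref{apriori} is in the spirit of Bourgain's work on polynomial bounds and on high-low decompositions \cite{Bo1,Bo2}. The idea that errors can descend from infinitely small scales in finite time goes back to Lorenz \cite{Lo}. Cascades from infinite frequency give non-uniqueness in the work of Christ \cite{Ch}, on generalized solutions of the periodic cubic equation, and of Coiculescu and Palasek \cite{CP}, on the Navier--Stokes equations.

\begin{remark}
If $s<-d/2$, the data of Theorem \ref{main} occur in every $H^s$ neighbourhood of $a\delta$. So the result of \cite{BV} cannot be part of a Cauchy theory in Sobolev spaces, although scaling would allow one.
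\end{remark}

\begin{remark}
We do not treat the defocusing equation, whose plane waves are stable, nor the range $\frac2{d-2}\le\al<\frac4d$ for $d\ge5$. Our data are not finite measures, and the theorem does not decide uniqueness in that class.
\end{remark}

Sections 2 and 3 contain general estimates. The datum is built in \S4, and \S5 describes the passage from one generation to the preceding one. Theorem \ref{main} is proved in \S6. A technical lemma is left to the last section.

\section{Notation and a stability estimate}

Constants $C$ (large) and $c$ (small) depend only on $d$ and $\al$. We put
$$F(z)=|z|^\al z,\qquad \cL u=iu_t+\Delta u+F(u),\qquad \al'=\min(\al,1),\qquad p=2+2\al .$$
We write $F'(a)z=\partial F(a)z+\bar\partial F(a)\bar z$ and $\cR(a,z)=F(a+z)-F(a)-F'(a)z$. Considering separately $|z|\le|a|/2$ and $|z|>|a|/2$, one finds
\begin{gather}
|\cR|\le C\big(|z|^{1+\al}+|a|^{\al-\al'}|z|^{1+\al'}\big),\qquad
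|a||\cR|\le C\big(|a|^\al|z|^2+|z|^{2+\al}\big),\label{R}\\
|F(a+z)-F(a)-F(z)|\le C\min(|a|,|z|)\max(|a|,|z|)^\al .\label{minmax}
\end{gather}
The pair $(q,p)$ with $q=4(1+\al)/(d\al)$ is admissible, and \eqref{range} says that $q>1+\al$ and $q>2$. In particular $H^1\subset L^p$, and
\begin{equation}\label{GN}
\|w\|_p\le C\|w\|_2^{1-1/q}\|w\|_{H^2}^{1/q},\qquad 1-1/q>1/2 .
\end{equation}

Write $\|f\|_{1,2}=\|f\|_{L^1_tL^2_x}$. On a time interval $I$ of length at most $1$, with left endpoint $t_I$, let
$$\|u\|_X=\|u(t_I)\|_2+\|iu_t+\Delta u\|_{1,2},\qquad \|u\|_Y=\|u\|_{L^{1+\al}_tL^p_x}.$$
The Strichartz estimates (see \cite{Ca}) and H\"older's inequality give
$$\|u\|_{L^\infty L^2}\le\|u\|_X,\qquad \|u\|_Y\le C|I|^c\|u\|_X,\qquad \||u|^\al v\|_{1,2}\le\|u\|_Y^\al\|v\|_Y .$$
Hence the usual $L^2$ theory applies to $\cL u=f$. If $B\ge2$, $\|u(0)\|_2\le B$ and $\|f\|_{1,2}\le1$, the solution exists on $[0,1]$ and $\|u\|_X\le B^C$.

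Interpolating between $L^2_{t,x}$ and an admissible pair close to $(q,p)$, we have for every measurable set $E\subset I\times\R^d$
\begin{equation}\label{interp}
\|1_Eu\|_Y\le C\|1_Eu\|_{L^2_{t,x}}^c\|u\|_X^{1-c}.
\end{equation}
Therefore, if $\|w\|_X+\|\jx w\|_{L^\infty L^2}\le B$ and $R\ge1$, splitting at $|x|=R$ gives
\begin{equation}\label{gain}
\||w|^\al v\|_{1,2}\le CB^\al\Big(R^{-c}\|v\|_X+\|v\|^c_{L^2(I\times\{|x|\le R\})}\|v\|_X^{1-c}\Big).
\end{equation}
Finally, let $P_{\le Q}$ and $P_{>Q}$ be smooth frequency cutoffs. The local smoothing estimate $\|(-\Delta)^{1/4}e^{it\Delta}\phi\|_{L^2(\R\times\{|x|\le R\})}\le CR^{1/2}\|\phi\|_2$ (see \cite{KPV2}) and Minkowski's inequality give
\begin{equation}\label{smooth}
\|P_{>Q}v\|_{L^2(I\times\{|x|\le R\})}\le C(R/Q)^{1/2}\|v\|_X .
\end{equation}

In the next lemma the exact value of $\gamma$ matters.

\begin{lemma}\label{stab}
Let $u$ and $U$ be defined on $[0,T]$, with $|U|\le A$, and let $z=u-U$ have locally finite $X$ norm. Put
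$$f=\cL u-\cL U,\quad \gamma=\frac\al2A^\al,\quad \zeta_0=\|z(0)\|_2+\|f\|_{1,2},\quad \zeta=A^{\frac{\al d}4-1}\zeta_0e^{\gamma T}.$$
If $\zeta\le c$, then $\|z(t)\|_2\le2\zeta_0e^{\gamma t}$. Moreover, if $i\tilde z_t+\Delta\tilde z+F'(U)\tilde z=\tilde f$, then
$$e^{-\gamma t}\|z(t)-\tilde z(t)\|_2\le\|z(0)-\tilde z(0)\|_2+\|f\|_{1,2}+\int_0^te^{-\gamma t'}\|\tilde f(t')\|_2\,dt'+C\zeta_0\zeta^{\al'}.$$
\end{lemma}

\begin{proof}
By scaling we may take $A=1$. Since $\partial F(U)$ is real and $|\bar\partial F(U)|\le\gamma$, a solution of the linearized equation satisfies $\frac d{dt}\|\tilde z\|_2\le\gamma\|\tilde z\|_2+\|\tilde f\|_2$. The function $z$ solves that equation with source $f-\cR(U,z)$.

Suppose that $\|z(t)\|_2\le2\zeta_0e^{\gamma t}$ on $[0,T']$. On a subinterval of length at most $1$ starting at $t$, we have $\|z\|_X\le C\zeta_0e^{\gamma t}+C\|z\|_X^{1+\al}$. Hence $\|z\|_X\le C\zeta_0e^{\gamma t}$ by continuity. By \eqref{R} and the Strichartz estimates, $\|\cR\|_{1,2}\le C(\zeta_0e^{\gamma t})^{1+\al'}$ on this subinterval. Summing a geometric series,
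$$\int_0^{T'}e^{-\gamma t}\|\cR\|_2\,dt\le C\zeta_0\zeta^{\al'}.$$
This improves the assumed bound, so we can take $T'=T$. The second assertion follows from the linear estimate applied to $z-\tilde z$.
\end{proof}

\section{A priori estimates}\label{apriori}

\subsection{A polynomial bound}
Let $\|w\|_\Sigma=\|w\|_{H^2}+\|\jx^2w\|_2$.

\begin{lemma}\label{poly}
Let $\cL w=f$ on an interval $[0,T]\subset[0,1]$, with $\|w(0)\|_\Sigma\le B$, $B\ge2$, and $\|f\|_{L^1\Sigma}\le1$. Then $\|w\|_{L^\infty\Sigma}+\|w\|_X\le B^C$.
\end{lemma}

\begin{proof}
By approximation and $L^2$ stability we may assume that $f$ is smooth in time. Kato's $H^2$ theory \cite{Ka,Ca} then justifies the computations below.

We know that $\|w\|_X\le B^C$. The time derivative of the energy is bounded by $\|\nabla w\|_2\|\nabla f\|_2+\|w\|_p^{1+\al}\|f\|_2$. By the Gagliardo--Nirenberg inequality, both $\|w\|_p^{1+\al}$ and the potential energy are at most $B^C\|\nabla w\|_2^{\al d/2}$. As $\al d/2<2$, we get $\|w\|_{L^\infty H^1}\le B^C$. The identity
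\begin{equation}\label{weight}
\frac d{dt}\|mw\|_2^2=4\Im\int m\,\bar w\,\nabla m\cdot\nabla w+2\Im\int m^2f\bar w,
\end{equation}
with $m=\jx$, then gives $\|\jx w\|_{L^\infty L^2}\le B^C$.

Let $\Omega=\Delta w+F(w)$. Then $w_t=i(\Omega-f)$ and
$$i\Omega_t+\Delta\Omega=\Delta f+iF'(w)w_t,$$
so that $\|\Omega\|_X\le B^C+C\||w|^\al\Omega\|_{1,2}$. The $H^1$ bound gives $\|P_{\le Q}\Omega\|_{L^\infty H^1}\le Q^2B^C$. For $P_{>Q}\Omega$ we use \eqref{gain} and \eqref{smooth} with $R=Q^{1/2}$. This yields
$$\|\Omega\|_X\le B^CQ^2+B^CQ^{-c}\|\Omega\|_X .$$
Taking for $Q$ a large power of $B$, we obtain $\|w\|_{L^\infty H^2}\le B^C$. To conclude, use \eqref{weight} with $m=\jx^2$, together with
$$\|\jx\nabla w\|_2^2\le\|\jx^2w\|_2\|\Delta w\|_2+2\|\jx w\|_2\|\nabla w\|_2 .\qedhere$$
\end{proof}

\subsection{Four waves that cross once}\label{four}
Let $\be=(1,0,\dots,0)$. Let $\xi_0=0,\xi_1,\xi_2,\xi_3$ be real numbers at mutual distances at least $N/2$. Fix $t_*\in[0,1]$, put $\tau=t-t_*$, and define the Galilean transformations
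$$(G_\nu w)(t,x)=e^{i(\xi_\nu x_1-\xi_\nu^2\tau)}\,w(t,x-2\xi_\nu\tau\be).$$
They commute with $\cL$ and preserve the norms $X$, $Y$ and $L^1L^2$. Let $\chi\in C_c^\infty(\{|x|<2\})$ be a cutoff equal to $1$ on the unit ball, and set
$$K=N^{1/10},\qquad \Pi=\chi(-i\nabla/K)\,\chi(x/K),\qquad \delta=N^{-9/10},\qquad J=[t_*-\delta,t_*+\delta].$$

\begin{lemma}\label{split}
Let $N\ge C$ and $2\le B\le N^{c}$. Suppose that $\cL u=f$ on $[0,1]$, with $\|f\|_{1,2}\le N^{-2}$, and that $u(0)=\sum_{\nu=0}^3(G_\nu a_\nu)(0)$ with $\|a_\nu\|_\Sigma\le B$. Then there are functions $w_\nu$, $r$, $g$ such that
$$u=\sum_{\nu=0}^3G_\nu w_\nu+r,\qquad w_\nu(0)=a_\nu,\qquad\cL w_\nu=\Pi G_\nu^{-1}g,$$
and, with $\cI=F(\sum G_\nu w_\nu)-\sum F(G_\nu w_\nu)$,
\begin{gather}
\|w_\nu\|_{L^\infty\Sigma}+\|w_\nu\|_X\le B^C,\qquad \|g\|_{1,2}+\|r\|_X\le B^CN^{-1},\label{s1}\\
\|g+1_J\,\cI\|_{1,2}\le B^CN^{-1-c}.\label{s2}
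\end{gather}
\end{lemma}

\begin{proof}
Write $v_\nu=G_\nu w_\nu$ and $\Pi_\nu=G_\nu\Pi G_\nu^{-1}$. Given $u$, we solve the system
$$\cL v_\nu=\Pi_\nu g,\qquad g=f-F(u)+\sum F(v_\nu).$$
It is locally well posed in $L^2$, by contraction in $X$. The remainder satisfies $r(0)=0$ and $ir_t+\Delta r=(1-\sum\Pi_\nu)g$, so $\|r\|_X\le C\|g\|_{1,2}$. We work on an interval $[0,T]$ on which $\|g\|_{1,2}\le N^{-1/2}$ and improve this bound. By continuity we will then reach $T=1$.

Since $\|\Pi\phi\|_\Sigma\le CK^2\|\phi\|_2$, Lemma \ref{poly} gives the first part of \eqref{s1}. By \eqref{GN}, applied after a cutoff, $\|w_\nu(t)\|_{L^p(|x|\ge R)}\le B^C\langle R\rangle^{-1-c}$. At each point, $|\cI|\le Cm_1^\al m_2$, where $m_1\ge m_2$ are the two largest of the $|v_\nu|$. Moreover, at most one of the centres $2\xi_\nu\tau\be$ lies at distance less than $N|\tau|/2$ from that point. Hence
\begin{equation}\label{Idecay}
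\|\cI(t)\|_2\le B^C\langle N\tau\rangle^{-1-c}.
\end{equation}

Next we show that $r$ interacts weakly with each $v_\nu$. Let $\tilde r=G_\nu^{-1}r$, $Q=K^{1/2}$ and $R=K^{1/4}$. We estimate $\tilde r$ on $\{|x|\le R\}$. The part $P_{>Q}\tilde r$ is covered by \eqref{smooth}. The cutoff $P_{\le Q}$ annihilates the terms of the source that contain $\Pi_{\nu'}$ with $\nu'\ne\nu$, so only $(1-\Pi)G_\nu^{-1}g$ remains. If $\phi$ is supported in $\{|x|\le R\}$, $|t|\le1$ and $\psi=e^{it\Delta}P_{\le Q}\phi$, then
$$\|(1-\Pi^*)\psi\|_2=\|(1-\chi(x/K))\psi\|_2\le K^{-1}\|x\psi\|_2\le CK^{-1}(R+Q)\|\phi\|_2 .$$
By duality and Duhamel's formula, this bounds $P_{\le Q}\tilde r$. Altogether
$$\|\tilde r\|_{L^2([0,T]\times\{|x|\le R\})}\le CK^{-1/8}\|g\|_{1,2},$$
and \eqref{gain} gives $\||v_\nu|^\al r\|_{1,2}\le B^CN^{-c}\|g\|_{1,2}$.

Now $g+\cI=f-F(u)+F(u-r)$. Therefore
$$\|g+\cI\|_{1,2}\le N^{-2}+B^CN^{-c}\|g\|_{1,2}+C\|g\|_{1,2}^{1+\al}.$$
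With \eqref{Idecay}, this gives first $\|g\|_{1,2}\le B^C/N$, and then \eqref{s2}.
\end{proof}

\section{The initial datum}

From now on $\al\ne2$; under \eqref{range}, this is the same as $(d,\al)\neq(1,2)$. It is enough to prove the theorem for $-1<s<0$.

\subsection{Parameters}
Fix an even function $\varphi_1\in C^\infty(\R;[0,1])$ which equals $1$ on $[-1,1]$, is positive exactly on $(-2,2)$, and equals $e^{-1/(2-|x|)}$ for $|x|<2$ close to $2$. Let $\varphi(x)=\prod_i\varphi_1(x_i)$. A \emph{packet} is a function $a\varphi(x/\ell)$, possibly translated and boosted. Put
\begin{equation}\label{h}
h(x)=\|\varphi_1\|_2^{-2}\int_\R\varphi^2(x-y\be)\,\varphi\Big(\frac{x-4y\be}{11}\Big)\,dy .
\end{equation}
This function is smooth, equals $1$ on $[-1,1]^d$, and is supported in $[-10,10]^d$.

Generation $0$ is any finite sum $U_0$ of translated packets with disjoint supports. Such sums are dense in $H^s$. Indeed, given $f\in C_c^\infty$, place in each cube of a fine grid a packet with the same integral as $f$ on that cube. The resulting sums have bounded supports and converge to $f$ weakly in $L^2$, hence strongly in $H^s$.

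Fix $\lambda\in(\al d/4,1)$ and let
$$\mu=\min\Big\{\al'\Big(\lambda-\frac{\al d}4\Big),\ 1-\lambda,\ \frac\al2\Big\}.$$
We choose $\epsilon>0$ small in terms of $d,\al,s$, then $M$ large in terms of $\epsilon$, and finally $N_0$ large in terms of all these and of $U_0$. Set
\begin{gather*}
N_j=N_0^{M^j},\qquad A_j=N_j^\epsilon,\qquad \eta_j=A_j^{-\lambda},\qquad \rho_j=A_j^{-\mu/6},\\
\gamma_j=k_j^2=\frac\al2A_j^\al,\qquad \ell_j=30^j,\qquad \delta_j=N_j^{-9/10}.
\end{gather*}
The sizes $\sigma_j$ of the seeds and the collision times $t_j$ are defined by
\begin{equation}\label{sigma}
\sigma_{j-1}=c_*\,\ell_j\,\rho_j^3\,\eta_jA_j^{1+\al}N_j^{-1},\qquad\sigma_je^{\gamma_jt_j}=\eta_jA_j ,
\end{equation}
where
$$c_*=\frac18\,|m_\al|\,\Big|\frac\al2-2-i\frac\al2\Big|\,\|\varphi_1\|_2^2,\qquad m_\al=\frac\al2\Big(\frac{\al^2}4-1\Big)\neq0 .$$
Then $N_{j+1}^{-1}\le\sigma_j\le N_{j+1}^{-1/2}$, and $\gamma_jt_j$ is comparable to $\log N_{j+1}$. We put $t_j^-=t_j-\delta_j$.

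When working with generation $j$, we write $a\la b$ or $a=O_*(b)$ if $|a|\le C'(\log N_j)^{C'}b$, where $C'$ may depend on $\epsilon$, $M$ and $U_0$, but not on $j$ or $N_0$. Thus $\ell_{j+1}\la1$ and $t_j\la A_j^{-\al}$.

\subsection{The generations}
Each generation has its own Galilean frame, and we use the same letter for a function in all frames. Frame $0$ is the original one. Suppose that frame $j-1$ and $U_{j-1}$ have been defined. In that frame we use the notation of \S\ref{four}, with $N=N_j$, $t_*=t_j$, and $\xi_\nu=n_\nu N_j+\kappa_\nu$, where
$$(n_1,n_2,n_3)=(1,4,3),\qquad \kappa_1=\frac{4k_{j-1}-k_j}6,\qquad\kappa_2=-\frac{2k_j+k_{j-1}}3,\qquad\kappa_3=0 .$$
The two probes and the pump are
$$a_1=\rho_jA_j\,\varphi\Big(\frac x{\ell_j}\Big),\qquad a_2=\rho_jA_j\,\varphi\Big(\frac x{11\ell_j}\Big),\qquad a_3=A_j\,\varphi\Big(\frac x{10\ell_{j+1}}\Big).$$
We put $U_j=U_{j-1}+\sum_{\nu=1}^3(G_\nu a_\nu)(0)$. Frame $j$ is obtained from frame $j-1$ by applying $G_3^{-1}$, so that the pump is at rest at the origin in it. In frame $j$, the seed is
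$$S_j(x)=h(x/\ell_{j+1})\,e^{ik_jx_1}.$$

Let every packet move rigidly with its own velocity. Then, for $0\le t\le t_j^-$, the packets of generations at most $j$ have disjoint supports, contained in $\{|x|\le N_j\}$ in frame $j$. This follows by induction. In frame $j-1$ the older packets stay in $\{|x|\le N_{j-1}\}$, while the three new centres are at distance at least $N_j\delta_j=N_j^{1/10}$ from each other and from the origin.

In frame $0$, generation $j$ has frequencies comparable to $N_j$. For $-1<s<0$ we have
\begin{equation}\label{boost}
\|e^{i\xi x_1}w\|_{H^s}\le C|\xi|^s\|w\|_{H^1},\qquad|\xi|\ge1 .
\end{equation}
Hence $U_j$ converges in $H^s$ to a function $u_0$ with $\|u_0-U_0\|_{H^s}\le N_1^{s/2}$. The supports of the generations go to infinity, so $u_0$ is smooth. As $N_0$ can be taken arbitrarily large, the data $u_0$ obtained in this way are dense in $H^s$.

\subsection{Approximate solutions}
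The following lemma is proved in \S\ref{tech}.

\begin{lemma}\label{wkb}
Let $j\ge1$, and let $a\varphi(x/\ell)$ be a packet of generation at most $j$, seen at rest at the origin. There is a smooth function $W$ on $[0,t_j]\times\R^d$, supported in the support of the packet, such that:

i) $\|\cL W\|_{L^\infty H^1}+\|W(0)-a\varphi(\cdot/\ell)\|_{H^1}\le N_{j+1}^{-3}$;

ii) $W=ae^{i|a|^\al t}$ on $[-\ell,\ell]^d$;

iii) $W=a\varphi(x/\ell)e^{it|a\varphi(x/\ell)|^\al}+O_*(|a|t_j)$ and $|W_t|\la A_j^\al|W|$, and each fixed space derivative of $W$ is $O_*(|a|)$.
\end{lemma}

Let $\cU_j$ be the sum of these functions, each translated and boosted like its packet, over all packets of generations at most $j$. Their supports are disjoint on $[0,t_j^-]$. Hence, on this interval,
\begin{equation}\label{U}
\|\cL\cU_j\|_{1,2}+\|\cU_j(0)-U_j\|_2\le N_{j+1}^{-2},\qquad\frac\al2|\cU_j|^\al\le\gamma_j+\frac1{t_j}.
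\end{equation}

\section{From one generation to the preceding one}

Let $\beta\in[0,1]$. We say that a function $u$ on $[0,1]\times\R^d$, with finite $X$ norm, is \emph{of type $(j,\beta)$} if the following holds in frame $j$:

(a) $\|\cL u\|_{1,2}\le N_j^{-2}$ and $\|u(0)-U_j\|_\Sigma\le N_j^{-2}$;

(b) for some $t'\in[0,2t_{j+1}]$ and some $\beta_j\in\mathbb C$ with $|\beta_j|=\beta$,
$$\|u(t')-\cU_j(t')-\beta_j\sigma_jS_j\|_2+\|\cL u\|_{L^1([t',1];L^2)}\le\sigma_j/A_j .$$

The amplified seed is measured, again in frame $j$, by
$$\Gamma_j(u)=\frac{2\,\big|\langle u(t_j^-)-\cU_j(t_j^-),S_j\rangle\big|}{\eta_jA_j\|S_j\|_2^2}.$$

If $u$ is of type $(j,\beta)$, Lemma \ref{split} applies to it in frame $j-1$, with $N=N_j$ and $B=A_j^2$. We take $a_0=U_{j-1}$, whose norm in $\Sigma$ is at most $N_{j-1}^C\le B$, and we include the difference $u(0)-U_j$ in $a_3$.

\begin{prop}\label{step}
Let $j\ge2$ and let $u$ be of type $(j,\beta)$. Then $|\Gamma_j(u)-\beta|\la A_j^{-\mu}$, and the component $w_0$ given by Lemma \ref{split} is of type $(j-1,\beta)$.
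\end{prop}

The proof occupies this section. We drop the index $j$ from $N$, $A$, $\eta$, $\rho$, $\gamma$, $k$, $\ell$, $\delta$ and $t^-$. We write $D=N_{j-1}$ and $h_j=h(\cdot/\ell_{j+1})$.

\subsection{Amplification}
We work in frame $j$. On $[0,t']$, Lemma \ref{stab} gives $\|u-\cU_j\|_2\le CN^{-2}$. We apply the lemma again on $[t',t^-]$. By \eqref{U}, its exponential factor is at most $e\cdot e^{\gamma(t-t')}$. By (b) and \eqref{sigma}, we have $\zeta_0\la\sigma_j$ and $\zeta\la A^{\al d/4-\lambda}$. In particular
\begin{equation}\label{size}
\|u(t)-\cU_j(t)\|_2\la\eta A,\qquad0\le t\le t^- .
\end{equation}

On the support of $h_j$ we have $\cU_j=Ae^{iA^\al t}$. There, for $\tilde z=e^{iA^\al t}v$, the linearized equation becomes
$$iv_t+\Delta v+\gamma(v+\bar v)=0 .$$
If $\Delta v=-k^2v$, it reduces to $v_t=i\gamma\bar v$. So, with $b=\beta_je^{-iA^\al t'}$, it has the solution
$$v=e^{\gamma(t-t')}e^{i\pi/4}\Re\big(e^{-i\pi/4}be^{ikx_1}\big)+e^{-\gamma(t-t')}e^{-i\pi/4}\Re\big(e^{i\pi/4}be^{ikx_1}\big).$$
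Take $\tilde z=\sigma_je^{iA^\al t}h_jv$. Then $\tilde z(t')=\beta_j\sigma_jS_j$. The source $\tilde f$ comes only from the derivatives of $h_j$, so $\|\tilde f\|_2\la k\sigma_je^{\gamma(t-t')}$.

The relative errors in Lemma \ref{stab} are thus $A^{-1}$, $kt_j\la k^{-1}$ and $\zeta^{\al'}$, and all are $O_*(A^{-\mu})$. Since $\gamma(t'+\delta)\le A^{-1}$, we obtain
\begin{equation}\label{out}
\Big\|e^{-iA^\al t^-}(u-\cU_j)(t^-)-\frac{\eta A}2\big(be^{ikx_1}+i\bar be^{-ikx_1}\big)h_j\Big\|_2\la\eta A^{1-\mu}.
\end{equation}
The assertion on $\Gamma_j(u)$ follows.

\subsection{The packets before the collision}
Let $W_1,W_2,W_3$ be the functions of Lemma \ref{wkb} for generation $j$. The sources of the $w_\nu$ have norm at most $B^C/N$. Moreover $(\rho A)^\al t_j\le1$ and $D^\al t_j\le1$, so the probes and the older generations have no time to amplify errors. By Lemma \ref{stab},
\begin{equation}\label{passive}
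\|w_1-W_1\|_2+\|w_2-W_2\|_2\le B^C/N\ \text{ on }[0,t^-],\quad\|w_0-\cU_{j-1}\|_2\le B^C/N\ \text{ on }[0,t_j+\delta].
\end{equation}
For the same reason, on $[0,t^-]$ the function $w_0$ is within $B^C/N$ of the part of $\cU_j$ that comes from the older generations. Hence, in frame $j$, the function $z=w_3-W_3$ is within $B^C/N$ of $u-\cU_j$. So \eqref{size} and \eqref{out} hold with $z$ in place of $u-\cU_j$. We claim that
\begin{equation}\label{H1}
k^{-1}\|\nabla z(t)\|_2+\|\jx z(t)\|_2\la\eta A,\qquad0\le t\le t^- .
\end{equation}

Let $\mathcal G(w)=|w|^{\al+2}/(\al+2)$, and consider the relative energy
$$\mathcal E=\frac12\|\nabla z\|_2^2-\int\Big(\mathcal G(w_3)-\mathcal G(W_3)-\Re\big(F(W_3)\bar z\big)\Big).$$
With $f_3=\cL w_3-\cL W_3$, the equation gives
$$\frac{d\mathcal E}{dt}=\Re\big\langle\Delta z+F(w_3)-F(W_3),\,if_3\big\rangle-\Re\big\langle\cR(W_3,z),\partial_tW_3\big\rangle .$$
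By \eqref{s1}, the first term has time integral at most $B^C/N$. For the second we use \eqref{R}, the bound $|\partial_tW_3|\la A^\al|W_3|$, and $A^\al t_j\la1$. We get
$$\sup_t\|\nabla z\|_2^2\la1+\sup_t\int\big(A^\al|z|^2+|z|^{\al+2}\big).$$
Let $Z=\sup_t\|\nabla z\|_2/(k\eta A)$. By \eqref{size}, the Gagliardo--Nirenberg inequality and $\eta k^{d/2}\le1$, this reads $Z^2\la1+Z^{\al d/2}$. Hence $Z\la1$.

Now apply \eqref{weight} to $w_3$ with $m=(|x|-R)_+$, where the ball of radius $R\la1$ contains the support of $W_3$. On the support of $m$ we have $w_3=z$. Therefore $\|mz\|_2\la t_jk\eta A+KB^C/N$, and \eqref{H1} follows.

By \eqref{H1}, the Gagliardo--Nirenberg inequality and the definition of $\mu$,
\begin{equation}\label{nl}
\big\||z|^{1+\al}+A^{\al-\al'}|z|^{1+\al'}\big\|_2\la\eta A^{1+\al}(\eta k^{d/2})^{\al'}\la\eta A^{1+\al-\mu}.
\end{equation}

\subsection{The collision}
We now work in frame $j-1$. Put $\Theta=\eta A^{1+\al}/N$, so that $\sigma_{j-1}=c_*\ell\rho^3\Theta$. We call a term \emph{negligible} if its $L^2$ norm is $O_*(D^C\rho^{3+\al'}\Theta)$. Since $M$ is large, a negligible term is much smaller than $\sigma_{j-1}/A_{j-1}$. Terms of size $D^CA^{-\mu}\Theta$ are negligible, because $A^{-\mu}=\rho^6$. Terms of size $B^CN^{-1-c}$ are negligible, because $\epsilon$ is small.

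By \eqref{s1}, $w_0$ satisfies (a) for $j-1$. By \eqref{s2}, its source is negligible in $L^1L^2$ outside $J$. So it remains to prove that, for some $\vartheta\in\R$,
\begin{equation}\label{goal}
(w_0-\cU_{j-1})(t_j+\delta)=e^{i\vartheta}b\,\sigma_{j-1}S_{j-1}+\text{negligible}.
\end{equation}

\medskip\noindent\emph{Step 1. Reduction to frozen profiles.}
By Lemma \ref{stab}, $w_0-\cU_{j-1}$ is negligible at time $t^-$. On $J$, its $L^p$ norm is at most $B^CN^{-1/2}$, by \eqref{passive} and \eqref{GN}. Thus the integral of $\|F(w_0)-F(\cU_{j-1})\|_2$ over $J$ is at most $B^C\delta N^{-1/2}$, which is negligible. Also, $(e^{it\Delta}-1)\Pi$ has norm at most $CK^2\delta$ for $|t|\le2\delta$. By Duhamel's formula and \eqref{s2}, the left side of \eqref{goal} equals
$$i\,\Pi\int_J\cI\,dt+\text{negligible}.$$

By \eqref{s1} and the equation, each $w_\nu$ varies on $J$ by at most $B^C\delta$ in $L^2$, hence by at most $B^C\delta^{1/2}$ in $L^p$. Using also \eqref{passive}, we may therefore replace $w_0,w_1,w_2,w_3$ in $\cI$ by the time-independent profiles
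$$\cU_{j-1}(t^-),\qquad W_1(t^-),\qquad W_2(t^-),\qquad W_3(t^-)+z(t^-).$$
The error in the integral is at most $B^C\delta^{3/2}$, which is negligible. From now on $W_\nu$ and $z$ are evaluated at $t^-$. We let $v_\nu$ be the image of the $\nu$-th profile under $G_\nu$, and put $V=v_1+v_2+v_3$ and $y=x-6N\tau\be$.

\medskip\noindent\emph{Step 2. The older generations play no role.}
Let $\mathcal X=F(v_0+V)-F(v_0)-F(V)$. The function $v_0$ is bounded by $D$ and supported in $\{|x|\le D\}$. Let $E$ be the union of the moving supports of $W_1,W_2,W_3$. Outside $E$ we have $|V|=|z(y)|$, and on $E$ we have $|V|\le CA+|z(y)|$. So \eqref{minmax} gives
$$|\mathcal X|\le CD^{1+\al}\,1_{|x|\le D}\Big(A^\al1_E+(1+A^{\al-1})|z(y)|+1_{\al>1}\,A^{-1}|z(y)|^{1+\al}\Big).$$
We integrate in time the $L^2$ norm of each of the three terms.

The set $E$ meets the ball $\{|x|\le D\}$ during a time $O_*(D/N)$. The first term therefore contributes $O_*(D^CA^\al/N)$.

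By the Cauchy--Schwarz inequality in $\tau$,
$$\int\|z(y)\|_{L^2(|x|\le D)}\,d\tau\le CD^{3/2}N^{-1}\|\jx z\|_2 .$$
By \eqref{H1}, the second term contributes $O_*(D^C(\eta A+\eta A^\al)/N)$.

For the third term, the rescaled Sobolev inequality on a ball of radius $D$ gives
$$\|z\|_{L^p}^{1+\al}\le Ck^{\al d/2}\big(\|z\|_{L^2}+k^{-1}\|\nabla z\|_{L^2}\big)^{1+\al},$$
all norms being taken on that ball. Since $1+\al>2$, integration in $\tau$ and \eqref{H1} bound its contribution by $O_*(D^C\eta A^\al/N)$.

In total,
$$\int_J\|\mathcal X\|_2\,dt\la D^C(A^{\lambda-1}+A^{-\al})\,\Theta\la D^CA^{-\mu}\Theta,$$
which is negligible.

\medskip\noindent\emph{Step 3. Averaging.}
For $\nu=1,2,3$ write $v_\nu=b_\nu e^{i(n_\nu Nx_1-n_\nu^2N^2\tau)}$. Thus $b_\nu$ is the translated profile multiplied by $e^{i\omega_\nu}$, where
$$\omega_\nu=\kappa_\nu x_1-(2n_\nu N\kappa_\nu+\kappa_\nu^2)\tau .$$
The functions $b_\nu$, $\nabla b_\nu$ and $N^{-1}\partial_\tau b_\nu$ are bounded by $B^C$ in $L^p$. With $\mathbf b=(b_1,b_2,b_3)$, we have $F(V)=H(\mathbf b,Nx_1,N^2\tau)$, where
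$$H(\mathbf b,\theta,\theta')=F\Big(\sum_\nu b_\nu e^{i(n_\nu\theta-n_\nu^2\theta')}\Big).$$
Let $\Phi(\mathbf b)$ be the mean of $H$ over $(\theta,\theta')$. Taking primitives, we can write $H-\Phi=\partial_\theta H_1+\partial_{\theta'}H_2$, where the $H_i$ are periodic, $|H_i|\le C|\mathbf b|^{1+\al}$ and $|\nabla_{\mathbf b}H_i|\le C|\mathbf b|^\al$. We integrate by parts in $x_1$ and in $\tau$, and use $\|\Pi\partial_{x_1}\|\le CK$. This gives
$$\Big\|\Pi\int_J\big(F(V)-\Phi(\mathbf b)\big)\,dt\Big\|_2\le B^C\big(K\delta N^{-1}+N^{-2}\big),$$
which is negligible. The same argument applies to each $F(v_\nu)$, $\nu\ge1$, whose mean is zero. So only $\Pi\int_J\Phi(\mathbf b)\,dt$ remains.

The map $(\theta_0,\theta,\theta')\mapsto(\theta_\nu)=(\theta_0+n_\nu\theta-n_\nu^2\theta')_{\nu=1,2,3}$ is a surjective homomorphism of $\mathbb T^3$, so it preserves Haar measure. By \eqref{res}, $\theta_0=2\theta_1+\theta_2-2\theta_3$. Using the gauge invariance of $F$, we find
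$$\Phi(\mathbf b)=\frac1{4\pi^2}\int_{\mathbb T^2}F\big(b_3+b_1e^{i\theta_1}+b_2e^{i\theta_2}\big)\,e^{-i(2\theta_1+\theta_2)}\,d\theta_1d\theta_2 .$$
This function vanishes if $b_1b_2=0$. Multiplying each $b_\nu$ by $e^{i\omega_\nu}$ multiplies it by $e^{i(2\omega_1+\omega_2-2\omega_3)}$. Here $\omega_3=0$, and $\kappa_1,\kappa_2$ were chosen so that
\begin{equation}\label{phase}
2\omega_1+\omega_2=k_{j-1}x_1-ky_1+O(k^2|\tau|).
\end{equation}

\medskip\noindent\emph{Step 4. The main term.}
Where the two probes overlap we have $|\tau|+|x|/N\le C\ell/N$ and $y\in[-27\ell,27\ell]^d$. There $W_3(y)=Ae^{iA^\al t^-}$ and $h_j(y)=1$. The last term of \eqref{phase} is then $O_*(k^2/N)$, and it contributes a negligible error. Put $\hat z=e^{-iA^\al t^-}z(y)$. Up to a constant factor of modulus one, we are left with
$$e^{ik_{j-1}x_1}\int e^{-iky_1}\,\Phi(W_1,W_2,A+\hat z)\,d\tau,$$
where $W_\nu$ is evaluated at $x-2\xi_\nu\tau\be$.

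We expand $\Phi$ to first order in $\hat z$. By \eqref{R} and \eqref{nl}, the remainder contributes $O_*(A^{-\mu}\Theta)$.

The term of order zero is $\Phi(W_1,W_2,A)$. It is smooth, because $|W_\nu|\le2\rho A$, and it has compact support in $\tau$. Each derivative in $\tau$ costs a factor $O_*(N)$, whereas the phase $ky_1$ has speed $6Nk$. Repeated integration by parts shows that this term is negligible.

For the linear term, Taylor's formula in $b_1,b_2$ shows that its value is
$$\tfrac12W_1^2W_2\big(\partial^4F(A)\,\hat z+\partial^3\bar\partial F(A)\,\bar{\hat z}\big)+O(\rho^4A^\al|\hat z|).$$
Since $\partial^3F(w)=m_\al|w|^{\al-4}\bar w^2$, we have
$$\partial^4F(A)=m_\al\Big(\frac\al2-2\Big)A^{\al-3},\qquad\partial^3\bar\partial F(A)=m_\al\frac\al2A^{\al-3}.$$
By Lemma \ref{wkb} iii), $W_\nu=a_\nu+O_*(\rho^{1+\al}A)$ for $\nu=1,2$. So we may replace $W_\nu$ by $a_\nu$, and then $\xi_\nu$ by $n_\nu N$, with negligible errors. By \eqref{out}, we may also replace $\hat z$ by $\frac{\eta A}2(be^{iky_1}+i\bar be^{-iky_1})$.

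The terms containing $\bar b$ now carry the factor $e^{-2iky_1}$, and one integration by parts shows that they are negligible. The terms containing $b$ do not oscillate. Their sum is
$$\frac14m_\al\Big(\frac\al2-2-i\frac\al2\Big)\,b\,\rho^3\eta A^{1+\al}\,e^{ik_{j-1}x_1}\int\varphi^2\Big(\frac{x-2N\tau\be}\ell\Big)\varphi\Big(\frac{x-8N\tau\be}{11\ell}\Big)\,d\tau .$$
By \eqref{h}, the last integral equals $\frac\ell{2N}\|\varphi_1\|_2^2\,h(x/\ell)$. By \eqref{sigma}, the whole expression is therefore $b\,\sigma_{j-1}S_{j-1}$ times a constant of modulus one.

Finally, $\|(1-\Pi)S_{j-1}\|_2\la k_{j-1}/K$, so applying $\Pi$ changes this by a negligible term. This proves \eqref{goal}. Hence $w_0$ satisfies (b) with $t'=t_j+\delta$, and Proposition \ref{step} is proved.\qed

\section{Proof of Theorem \ref{main}}

Fix $\beta\in[0,1]$. Let $u_n$ be the solution of the equation whose datum, in frame $n$, is $U_n+\beta\sigma_nS_n$. These data belong to $C_c^\infty$. In frame $0$ they converge to $u_0$ in $H^s$, whatever the value of $\beta$. By \eqref{U}, $u_n$ is of type $(n,\beta)$, with $t'=0$. Applying Proposition \ref{step} repeatedly, we obtain functions $u_n^j$ of type $(j,\beta)$ for $1\le j\le n$, with $u_n^n=u_n$.

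We work in frame $0$. By \eqref{s1}, for fixed $j$ the functions $u_n^j$, $n>j$, are bounded in $L^\infty\Sigma$. The difference $u_n^i-u_n^{i-1}$ is the sum of four terms. One is the remainder $r$, with $\|r\|_X\le A_i^C/N_i$. The other three are boosts, with frequencies comparable to $N_i$, of functions bounded by $A_i^C$ in $L^\infty\Sigma\cap X$. The norm of such a boost in $L^2([0,1]\times\{|x|\le R\})$ is at most $C_RA_i^CN_i^{-1/2}$. Using \eqref{boost} and \eqref{interp}, and summing over $i>j$, we get
\begin{equation}\label{tail}
\|u_n-u_n^j\|_{L^\infty H^s}\le N_{j+1}^{s/2},\qquad\|1_{|x|\le R}(u_n-u_n^j)\|_Y\le C_RN_{j+1}^{-c}.
\end{equation}

The first bound shows that the values $u_n(t)$ stay in a compact subset of $H^s$. The second shows that $F(u_n)$ is equi-integrable in time with values in $L^2_{loc}$. By the equation, the $u_n$ are then equicontinuous in time as distributions, and hence in $H^s$. So a subsequence converges in $C([0,1];H^s)$ to a function $u^\beta$ with $u^\beta(0)=u_0$.

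The second bound in \eqref{tail}, with the bound on $u_n^j$ in $L^\infty\Sigma$, also shows that spatial mollifications of $u_n$ approximate $u_n$ in $L^{1+\al}L^p_{loc}$, uniformly in $n$. The subsequence therefore converges in that space as well. Thus $F(u_n)\to F(u^\beta)$ in $L^1L^2_{loc}$, and $u^\beta$ solves \eqref{nls}. This proves i).

The functional $\Gamma_j$ is continuous on $C([0,1];H^s)$. In frame $0$, its test function has $H^{-s}$ norm at most $N_j^2$, and its denominator is at least $1$. By Proposition \ref{step} and \eqref{tail}, for $n\ge j\ge2$,
$$|\Gamma_j(u_n)-\beta|\la A_j^{-\mu}+N_j^2N_{j+1}^{s/2}.$$
Letting $n\to\infty$ and then $j\to\infty$, we conclude that
$$\beta=\lim_{j\to\infty}\Gamma_j(u^\beta).$$
The functional $\Gamma_j$ does not depend on $\beta$, and it involves only the time $t_j^-$, which tends to $0$. So $\beta$ is determined by the restriction of $u^\beta$ to any interval $[0,T]$. This proves ii).\qed

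\section{A technical lemma}\label{tech}

We prove Lemma \ref{wkb}. Write $\varphi(x/\ell)=e^{-\psi(x)}$ on the interior of its support. By the choice of $\varphi_1$, the derivatives of $\psi$ of order $n$ are $O_*((1+\psi)^{n+1})$. On the set $\mathcal O=\{\psi\le2\log^2N_j\}$, every fixed derivative of $\psi$ is therefore $O_*(1)$.

The function $ae^\phi$ solves the equation if
$$\phi_t=i|a|^\al e^{\al\Re\phi}+i\mathcal Q(\phi),\qquad\mathcal Q(\phi)=\Delta\phi+\nabla\phi\cdot\nabla\phi .$$
Starting from $\phi_{-1}=0$, define $\phi_n$ on $[0,t_j]\times\mathcal O$ by
$$\partial_t\phi_n=i|a|^\al e^{\al\Re\phi_n}+i\mathcal Q(\phi_{n-1}),\qquad\phi_n(0)=-\psi .$$
This system is triangular. One integration in time gives $\Re\phi_n$, and a second one gives $\Im\phi_n$. In particular $\phi_0=-\psi+it|a|^\al e^{-\al\psi}$.

Recall that $|a|^\al t_j\la1$ and $t_j\la N_j^{-\al\epsilon}$. By induction on $n$, all fixed space derivatives of $\phi_n$ are $O_*(1)$. For $n\ge1$, the difference $\phi_n-\phi_{n-1}$ and its fixed space derivatives are $O_*(t_j^n)$. Therefore
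$$\cL(ae^{\phi_n})=ae^{\phi_n}\big(\mathcal Q(\phi_n)-\mathcal Q(\phi_{n-1})\big)=O_*(A_jt_j^n),$$
and the same bound holds for its gradient. We fix $n$, depending only on $\al$, $\epsilon$ and $M$, so that $A_jt_j^n\la N_{j+1}^{-4}$.

Let $\chi_1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
$$W=\chi_1\big(\psi/\log^2N_j\big)\,ae^{\phi_n}.$$
The errors caused by the cutoff are $O_*(A_j^Ce^{-\log^2N_j})$ in $H^1$, which is smaller than any fixed negative power of $N_j$. This gives i). On $[-\ell,\ell]^d$ the function $\psi$ vanishes with all its derivatives, so $\phi_n=i|a|^\al t$ there. This gives ii). Finally, iii) follows from $\phi_n-\phi_0=O_*(t_j)$, from $\partial_t\phi_n=O_*(A_j^\al)$, and from the bounds on the space derivatives of $\phi_n$.\qed

\end{document}
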